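\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\kk}{\mathbf k}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Does the linear part decide transitivity?]{Does the linear part decide the transitivity of a conservative toral endomorphism?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andersson proved that an area-preserving non-invertible covering of the two-torus is transitive whenever its linear part is. We show that the symplectic version of this theorem holds in every even dimension: a smooth non-invertible covering of a symplectic torus which multiplies the form by a constant is topologically weakly mixing whenever its linear part is transitive. The volume-preserving version fails in every dimension greater than two, even for Lipschitz coverings homotopic to expanding maps.
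\end{abstract}

\maketitle

\section{Introduction}

We consider non-invertible covering maps of tori which preserve Lebesgue measure, called conservative endomorphisms. A conservative diffeomorphism of a torus can always be deformed so as to have an invariant ball, so its homotopy class never forces transitivity. Non-invertible maps behave differently. Andersson \cite{And} proved that if a linear endomorphism of $\T^2$ of degree at least two is transitive, then so is \emph{every} conservative endomorphism homotopic to it. Ranter \cite{Ra} extended this to certain maps with critical points, and Andersson and Ranter \cite{AR} obtained a version for partially hyperbolic maps with large Jacobian.

These theorems concern $\T^2$, where two loops with independent homology classes must cross. This leaves the following problem.
\begin{quote}
In dimension greater than two, does transitivity of the linear part imply transitivity of a conservative endomorphism?
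\end{quote}
Andersson and Correa \cite{AC}, who expected transitivity to hold rather generally, proved it for skew products with circle fibres of degree at least two over a transitive base, under a condition on the Jordan form of the linear part. The other higher-dimensional criteria known to us, such as those of Lizana and Pujals \cite{LP} and Andersson \cite{And26}, assume some expansion of the derivative.

Area has two generalizations, the symplectic form and the volume, and they lead to opposite answers. Our main result concerns the first.

\begin{restatable}{thm}{mainthm}\label{t:main}
Let $\omega$ be a translation-invariant symplectic form on $\T^{2n}$, and let $f\colon\T^{2n}\to\T^{2n}$ be a $C^\infty$ map with $f^*\omega=c\,\omega$ for a constant $c$ with $|c|>1$. If no eigenvalue of the linear part of $f$ is a root of unity, then $f$ is topologically weakly mixing. In particular, $f$ is transitive.
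\end{restatable}

We call maps with $f^*\omega=c\,\omega$ and $|c|>1$ \emph{symplectic endomorphisms}. They are conservative, because their Jacobian $|c|^n$ equals their degree. The condition on eigenvalues says exactly that the linear part, itself a symplectic endomorphism, is transitive. Theorem~\ref{t:main} therefore determines all the homotopy classes in which every symplectic endomorphism is transitive. No hyperbolicity or invariant foliation is assumed, and the linear part may have contracting or neutral directions and invertible factors.

For volume the answer is negative, already in dimension three and in the most favourable homotopy classes.

\begin{restatable}{thm}{volthm}\label{t:vol}
For every linear endomorphism $A$ of $\T^3$ of degree at least two there is a volume-preserving bi-Lipschitz homeomorphism $\varphi$, isotopic to the identity and $C^\infty$ outside a Cantor set, such that $A\circ\varphi$ is not transitive.
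\end{restatable}

Products with the doubling map give non-transitive conservative endomorphisms of $\T^d$ homotopic to $x\mapsto2x$ for every $d\ge3$.

The proof of Theorem~\ref{t:main} runs as follows. If $f$ is not transitive, preservation of measure yields two disjoint invariant open sets $U,U'$. Their lifts, rescaled by the powers $A^{-m}$ of the linear part, are invariant under finer and finer lattices. We place a sheaf in each rescaled set. Rescaling divides symplectic distances by $|c|^m$, so these sheaves can be chosen to form two Cauchy sequences which do not tend to zero. Disjointness makes a Fourier transform of their product tend to zero, and this contradicts Fourier inversion.

We use the sheaf theory of Kashiwara and Schapira \cite{KS} and Tamarkin \cite{Ta,GS}, in the quantitative form developed by Asano and Ike \cite{AI} and Guillermou and Viterbo \cite{GV}. The contraction of symplectic distances by conformally symplectic maps was used by Arnaud, Humili\`ere and Viterbo \cite{AHV} to construct attractors of dissipative diffeomorphisms.

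We do not know whether the maps in Theorem~\ref{t:main} are always ergodic, or whether Theorem~\ref{t:vol} holds with $\varphi$ of class $C^1$.

\section{Preliminaries}

\subsection{Dynamical properties}
An \emph{endomorphism} of a torus $V/\Gamma$ is a covering map $f$ of degree at least two. Its \emph{linear part} is the linear map $A$ of $V$, with $A\Gamma\subset\Gamma$, which induces a map homotopic to $f$. A tilde denotes the lift of a map, or the full preimage of a set, in $V$. The map $f$ is
\begin{itemize}
\item \emph{conservative} if it preserves Lebesgue measure;
\item \emph{transitive} if for all nonempty open $B,B'$ there is $j\ge0$ with $f^j(B)\cap B'\ne\emptyset$;
\item \emph{topologically weakly mixing} if $f\times f$ is transitive.
\end{itemize}
A linear endomorphism is transitive if and only if none of its eigenvalues is a root of unity.

The next lemma is a form of \cite[Proposition 3.2]{And}. The same comparison of a set with its preimage is used for arcs of the circle in \cite{BCOT}.

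\begin{lemma}\label{l:two}
If a conservative endomorphism $f$ is not transitive, there are disjoint nonempty open sets $U,U'$ with $f(U)\subset U$ and $f(U')\subset U'$.
\end{lemma}

\begin{proof}
Choose nonempty open $B,B'$ such that $U=\bigcup_{j\ge0}f^j(B)$ misses $B'$, and put $U'=\bigcup_{j\ge0}f^j(B')$. The sets $U\subset f^{-j}(U)$ have the same measure. Hence the open set $B'\cap f^{-j}(U)$ is null, and so empty.
\end{proof}

\subsection{Sheaves and their length}
Let $\kk=\Z/2$ and let $X$ be a Euclidean space. A \emph{sheaf over $X$} is an object of the bounded derived category of sheaves of $\kk$-vector spaces on $X\times\R$; the last coordinate is called $t$. The convolution $F\star G$ is the proper direct image of $F(x,t)\otimes G(x,t')$ under $(x,t,t')\mapsto(x,t+t')$. Tamarkin's category $\cT(X)$ is the triangulated subcategory of those $F$ for which $\kk_{\{t\ge0\}}\star F\to F$ is an isomorphism. Since $R\Gamma_c([0,\infty);\kk)=0$,
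\begin{equation}\label{e:zero}
R\Gamma_c(C\times\R;F)=0\quad\text{for $F\in\cT(X)$ and locally closed $C\subset X$.}
\end{equation}
For $a\ge0$, the restriction $\kk_{\{t\ge0\}}\to\kk_{\{t\ge a\}}$ induces a natural morphism $\nu_a(F)$ from $F\in\cT(X)$ to its translate by $a$ in the $t$ direction. The \emph{length} of $F$ is
$$\ell(F)=\inf\{a\ge0:\nu_a(F)=0\}.$$
For example, $\ell(\kk_{[a,b)})=b-a$. If $F$ is supported in $\{|t|\le C\}$, then $\ell(F)\le2C$.

In a distinguished triangle $F'\to F\to F''\to$ we have $\ell(F)\le\ell(F')+\ell(F'')$. Indeed, if $\nu_b(F'')=0$ then $\nu_b(F)$ factors through a translate of $F'$, and if also $\nu_a(F')=0$ then $\nu_{a+b}(F)=0$.

Let $d(F,G)$ be the infimum, over all finite chains of morphisms in $\cT(X)$ joining $F$ to $G$ (arrows may point either way), of the sum of the lengths of their cones. This is a variant of the distances in \cite{AI,BCZ}. It is a pseudometric with values in $[0,\infty]$, and
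$$\ell(F)\le\ell(G)+d(F,G).$$

We use the following \emph{operations}:
\begin{itemize}
\item inverse images and proper direct images along maps of the base, in particular the restriction $F_q$ to $\{q\}\times\R$, and the direct image $\int_X$ along a projection $Y\times X\to Y$;
\item tensor product with a sheaf on the base, in particular $F_C=F\otimes\kk_{C\times\R}$;
\item convolution with a fixed sheaf;
\item the twist $F^S$ by a smooth function $S$ on the base, which is the direct image under $(x,t)\mapsto(x,t-S(x))$.
\end{itemize}
These are exact functors which commute with convolution by sheaves on $\R$. So they preserve Tamarkin's category and increase neither $\ell$ nor $d$. Inverse images along projections are omitted from the notation.

\subsection{Microsupports}
Write covectors of $X\times\R$ as $(x,t;\xi,\tau)$. Call $F$ \emph{positive} if $\tau>0$ on every nonzero covector of its microsupport $\MS(F)$, and in that case put
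$$\ms(F)=\{(x,\xi/\tau):(x,t;\xi,\tau)\in\MS(F),\ \tau>0\}\subset X\times X^*.$$
Call $F$ \emph{admissible} if it is positive and has compact support. Then $\ms(F)$ is compact. The estimates \cite[Propositions 5.4.4, 5.4.5, 5.4.14]{KS} give the following rules for positive sheaves. Positivity is what guarantees the non-characteristic condition in (M2).
\begin{itemize}
\item[(M1)] Twisting by $S$ adds $dS$ to the covectors of $\ms(F)$. Inverse image along $Y\times X\to X$ multiplies $\ms(F)$ by the zero section of $T^*Y$.
\item[(M2)] If $t$ is bounded on $\supp F$, then $F\star G$ is positive, and $\ms(F\star G)$ lies in the fibrewise sum of $\ms(F)$ and $\ms(G)$.
\item[(M3)] If $E$ is a sheaf over $Y\times X$ and $x$ is bounded on $\supp E$, then $\int_XE$ is positive and
$\ms(\int_XE)\subset\{(y,\eta):(y,x;\eta,0)\in\ms(E)\text{ for some }x\}$.
\item[(M4)] If $\ms(F)$ has no point over an open set $O\subset X$, then $F$ is locally constant on $O\times\R$.
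\end{itemize}
Put $\iota(q,p)=(q,-p)$. A locally constant sheaf on $\R$ with compact support vanishes. So (M2)--(M4) give a form of Tamarkin's separation theorem: for admissible $F,G$,
\begin{equation}\label{e:sep}
\ms(F)\cap\iota(\ms(G))=\emptyset\quad\Longrightarrow\quad\int_XF\star G=0.
\end{equation}

Suppose that an affine map $g$ of $X\times X^*$ multiplies the symplectic form by $c>0$ and that its linear part preserves $\{0\}\times X^*$. Then
$$g(q,p)=\bigl(bq+w,\ c\,(b^{T})^{-1}(p+dS(q))\bigr),$$
where $b\in GL(X)$ and $S$ is a polynomial of degree at most two with $S(0)=0$. Let $g_*$ be the direct image under $(q,t)\mapsto(bq+w,c(t-S(q)))$. This invertible functor preserves admissibility and multiplies $\ell$ and $d$ by $c$. Moreover
\begin{equation}\label{e:affine}
\ms(g_*F)=g(\ms(F)),\qquad \ell\bigl((g_*F)_{bq+w}\bigr)=c\,\ell(F_q).
\end{equation}
If $g$ is the translation by $v$, we write $v_*$.

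\subsection{Quantization}
We need two deeper results.

\begin{thm}[Guillermou, Kashiwara and Schapira]\label{t:gks}
If $\psi$ is a compactly supported Hamiltonian diffeomorphism of $X\times X^*$ and $F$ is admissible, there is an admissible $F'$ with $\ms(F')=\psi(\ms(F))$ and $\ell(F')=\ell(F)$.
\end{thm}

Here $F'$ is the image of $F$ under the equivalence constructed in \cite{GKS}. This equivalence has a properly supported kernel, moves microsupports by the homogeneous lift of $\psi$, and commutes with the morphisms $\nu_a$; see also \cite{GS} and \cite[Section 3]{AI}.

\begin{thm}[Guillermou {\cite{Gu}}; see also {\cite[Section 3.3]{Ike}}]\label{t:gui}
Let $M$ be a closed connected manifold and $L\subset T^*M$ a closed connected exact Lagrangian submanifold. There are $C>0$ and a positive sheaf $K$ on $M\times\R$ with $\ms(K)=L$ which is zero on $\{t\le-C\}$ and is the constant sheaf $\kk$ on $\{t\ge C\}$.
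\end{thm}

\section{Examples}

We begin with a special case of the transitivity statement which has a short proof. It shows where symplectic rigidity enters, and is not used later.

\begin{example}
Let $f$ be a symplectic endomorphism with linear part $x\mapsto kx$, $k\ge2$. The maps $h_m=k^{-m}\tilde f^m$ are symplectic, and $h_m-\mathrm{id}$ is bounded uniformly in $m$. Suppose that $U,U'$ are as in Lemma~\ref{l:two}, and take closed balls $B\subset\tilde U$, $B'\subset\tilde U'$. The sets $Z_m=h_m(B)\times h_m(B')$ lie in a fixed bounded part of $(\R^{4n},\omega\oplus-\omega)$, and they contain symplectic balls of a fixed size.

Complete $q=x-y$ to linear symplectic coordinates $(q,p)$. On $Z_m$ the function $q$ avoids $k^{-m}\Z^{2n}$. Let $s\colon\R\to[0,1]$ be a smoothing of the distance to $2\Z$, with $|s'|=1$ outside a neighbourhood of $\Z$. If this neighbourhood is small enough, then $H=k^{-m}\sum_is(k^mq_i)$ satisfies $|dH|\ge1$ on $Z_m$. The flow of $H$ therefore displaces $Z_m$ in a time independent of $m$, hence with energy $O(k^{-m})$. This contradicts Hofer's energy--capacity inequality \cite{Ho}.
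\end{example}

In general the maps $h_m$ are not uniformly bounded and the lattices do not become dense. Both difficulties occur in the next example.

\begin{example}
Let $b=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The hyperbolic endomorphism $A(q,p)=(bq,2b^{-1}p)$ of $\T^4$ doubles the standard symplectic form, so Theorem~\ref{t:main} applies in its homotopy class. Yet if $g$ is an area-preserving diffeomorphism homotopic to $b$ and equal to the identity on a disc, then $g\times2b^{-1}$ is smooth, conservative, homotopic to $A$ and not transitive.
\end{example}

Finally, the maps in Theorem~\ref{t:main} need not be locally eventually onto.

\begin{example}
Let $A$ be the doubling map of $\T^2$, let $\delta$ be small, and take disjoint closed intervals $I_1,\dots,I_4\subset[0,\delta]$ of length $\delta/8$. Choose an area-preserving diffeomorphism $\varphi$, isotopic to the identity, which maps the rectangles $I_i\times[0,2\delta]$ onto the four components of $A^{-1}([0,\delta]^2)$ by affine maps with positive diagonal linear parts. The segment $J=[0,\delta]\times\{0\}$ contains its preimage under $A\circ\varphi$. So no iterate of $\T^2\setminus J$ meets $J$.
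\end{example}

\section{Estimates for the length}

Throughout this section $N=\dim X$.

\subsection{Restriction to points}
Part (2) of the next lemma is a sheaf analogue of Viterbo's inverse reduction inequality \cite{Vi}.

\begin{lemma}\label{l:local}
Admissible sheaves belong to $\cT(X)$. For admissible $F,G$:
\begin{enumerate}
\item the maps $q\mapsto F_q$ and $v\mapsto v_*F$ are continuous with respect to $d$;
\item $\ell(F)\le(N+1)\sup_q\ell(F_q)$;
\item $\ell(F_q\star G_q)=\min\{\ell(F_q),\ell(G_q)\}$ for every $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a complex $E$ of sheaves on a Euclidean space $Z$ and a lower semicontinuous function $u$ on $X\times Z$, put
$$I_u(E)=\int_Z\kk_{\{t\ge u(x,z)\}}\otimes E\ \in\cT(X).$$
The sheaves $\kk_{\{t\ge u\}}$ and $\kk_{\{t\ge u'\}}$ both restrict onto $\kk_{\{t\ge\max(u,u')\}}$. Over a set on which $|u-u'|\le\eps$, the morphism $\nu_\eps$ vanishes on the two kernels, as one sees on stalks. Hence, for locally closed $C\subset X$,
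\begin{equation}\label{e:lip}
d\bigl(I_u(E)_C,I_{u'}(E)_C\bigr)\le2\sup_{C\times\supp E}|u-u'|.
\end{equation}

By compactness, $|\xi|\le R\tau$ on $\MS(F)$ for some $R>0$. The microlocal cut-off lemma \cite[Proposition 5.2.3]{KS}, in the form \cite[Proposition 4.9]{GS}, then says that $F$ is unchanged by convolution on the group $X\times\R$ with the constant sheaf on the cone $\{t\ge R|x|\}$. As $F$ has compact support, this reads
$$F\simeq I_u(F),\qquad u(x;y,s)=s+R|x-y|,\quad(y,s)\in Z=X\times\R.$$
In particular $F\in\cT(X)$.

(1) By \eqref{e:lip}, $d(F_q,F_{q'})\le2R|q-q'|$. For $v=(w,p)$ we have $v_*F\simeq I_{u_v}(F)$, where $u_v=s+R|x-w-y|-\langle p,x-w\rangle$. For bounded $v$ these sheaves are supported over a fixed compact set $C$, and \eqref{e:lip} applies again.

(2) Divide $X$ by a cubical grid into open cells of dimensions $0,\dots,N$ and of diameter at most $\eps$. If $C$ is a cell and $q\in C$, then \eqref{e:lip} gives $d(F_C,\kk_C\boxtimes F_q)\le2R\eps$. Thus $\ell(F_C)\le\ell(F_q)+2R\eps$. The skeleta filter $F$ in $N+1$ steps, and each graded piece is a finite direct sum of sheaves $F_C$. The length of such a sum is the maximum of the lengths. Now use subadditivity in triangles and let $\eps\to0$.

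(3) The sheaf $M=F_q$ lies in $\cT(\mathrm{pt})$, so $M\simeq I_u(M)$ with $u(s)=s$. Put $M'=I_{u'}(M)$ with $u'(s)=\eps\lceil s/\eps\rceil$. Then $d(M,M')\le2\eps$, and $M'$ is constant on each interval $[j\eps,(j+1)\eps)$, with the same stalk as $M$ at $j\eps$.

Each cohomology sheaf of $M'$ is thus given by a finite chain of linear maps. It is therefore a finite direct sum of sheaves $E_{[a,b)}$, where $E$ is a vector space. There is no $\mathrm{Ext}^i$ with $i\ge2$ between such sheaves, because $\kk_{[a,b)}=\kk_{(-\infty,b)}/\kk_{(-\infty,a)}$ and $R\Gamma((-\infty,r);E_{[a,b)})$ is concentrated in degree zero for all $r$. So $M'$ is a finite direct sum of shifted sheaves $E_{[a,b)}$.

Approximate $G_q$ in the same way. For $a\le b$ we have
$$\kk_{[0,a)}\star\kk_{[0,b)}\simeq\kk_{[0,a)}\oplus\kk_{[b,a+b)}[-1],$$
which has length $a$. The formula therefore holds for the approximations, and we let $\eps\to0$.
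\end{proof}

\subsection{The Fourier transform}
By a \emph{kernel} we mean a positive sheaf $K$ over $X\times X^*$ such that the covectors in $\ms(K)$ are bounded and, for some $C>0$, $K$ is zero on $\{t\le-C\}$ and is the constant sheaf $\kk$ on $\{t\ge C\}$. The simplest kernel is $K_0=\kk_{\{t\ge0\}}$. Every kernel lies in Tamarkin's category, by the cut-off lemma in the variable $t$. The restrictions $K\to\kk_{\{t\ge C\}}\leftarrow K_0$ have cones supported in $\{|t|\le C\}$, so
\begin{equation}\label{e:finite}
d(K,K_0)<\infty.
\end{equation}
For admissible sheaves $F$ over $X$ and $E$ over $X^*$, put
$$W_K(F)=\int_X(F\star K)^{-\langle p,q\rangle},\qquad\hat F=W_{K_0}(F),\qquad E^\vee=\int_{X^*}E^{\langle p,q\rangle}.$$
The last two are Tamarkin's Fourier transforms \cite{Ta}. We include a proof of his inversion formula.

\begin{lemma}\label{l:fourier}
The sheaves $W_K(F)$ and $E^\vee$ are admissible, $(\hat F)^\vee\simeq F[-N]$, and
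$$\ms\bigl(W_K(F)^\vee\bigr)\subset\{(q-\eta,p):(q,p;\xi,\eta)\in\ms(K),\ (q,p-\xi)\in\ms(F)\}.$$
\end{lemma}

\begin{proof}
By (M1)--(M3), $W_K(F)$ is positive, and every point of $\ms(W_K(F))$ has the form $(p,\eta-q)$ with $q,p,\xi,\eta$ as in the statement. These points form a bounded set. Locally uniformly in $p$, the sheaf $W_K(F)$ vanishes for $t\ll0$. For $t\gg0$ its stalk is $R\Gamma_c(X\times\R;F)$, which vanishes by \eqref{e:zero}. By (M4) it also vanishes for large $p$, so it is admissible.

In the same way $E^\vee$ is admissible and $\ms(E^\vee)\subset\{(-\zeta,p):(p,\zeta)\in\ms(E)\}$. This gives the stated inclusion.

The sheaf $(\hat F)^\vee$ is the proper direct image of $F(q,t)$ under
$$(q,p,q',t)\mapsto(q',\,t-\langle p,q'-q\rangle).$$
The closed set $\{q=q'\}$ contributes $F\otimes R\Gamma_c(X^*;\kk)=F[-N]$. In its complement, the fibre over a point $(q',t')$ is a bundle of affine spaces of dimension $N-1$ over $(X\setminus\{q'\})\times\R$. By \eqref{e:zero} the complement contributes nothing.
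\end{proof}

\section{Symplectic endomorphisms are weakly mixing}

\subsection{An invariant Lagrangian subspace}
The linear part of a symplectic endomorphism need not preserve a Lagrangian subspace, but its Cartesian square does.

\begin{lemma}\label{l:lag}
Let $A$ be a linear symplectic endomorphism of $(\T^{2n},\omega)$ and let $\Lambda_0=\bigcup_{m\ge0}A^{-m}\Z^{2n}$. Then $A\times A$ preserves a Lagrangian subspace $P$ of $(\R^{2n}\times\R^{2n},\omega\oplus-\omega)$ which lies in the closure of $\Lambda_0\times\Lambda_0$.
\end{lemma}

\begin{proof}
The covectors taking integer values on $\Lambda_0$ form the group $\Xi=\bigcap_m(A^T)^m\Z^{2n}$, on which $A^T$ acts as an automorphism. The common kernel $W$ of its elements is $A$-invariant, and by duality it lies in the closure of $\Lambda_0$.

The map $A^T$ multiplies the Poisson form $\omega^{-1}$ by $c$. If this form were nonzero on $\Xi$, then $c$ would be an eigenvalue of an automorphism of the lattice $\bigwedge^2\Xi$, hence an algebraic unit. This is impossible, since $c^n=\det A$ is an integer of modulus at least two. So $W$ contains its symplectic orthogonal $W^\omega$. The subspace
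$$P=\{(x,y)\in W\times W:x-y\in W^\omega\}$$
is invariant and isotropic, and its dimension is $\dim W+\dim W^\omega=2n$.
\end{proof}

\subsection{Sheaves in an invariant open set}\label{s:inv}
In this subsection $V=X\times X^*$ with $\dim X=N$, and $\Gamma\subset V$ is a lattice.

\begin{lemma}\label{l:move}
Let $\Phi$ be a symplectic diffeomorphism of $V$ which commutes with the translations in $\Gamma$. After adding a constant to $\Phi$, there is $C$ with the following property. For every admissible $F$ there is an admissible $QF$ such that
$$\ms(QF)\subset\Phi(\ms(F)),\qquad d(QF,F)\le C.$$
\end{lemma}

\begin{proof}
Write $\Phi(q,p)=(q',p')$ and consider
$$\tilde L=\{(q,p';\,p'-p,\,q-q'):(q,p)\in V\}\subset T^*V.$$
This is the image of the graph of $\Phi$ under a linear isomorphism, and it is invariant under translation of the base by $\Gamma$. So it covers an embedded torus $L\subset T^*(V/\Gamma)$.

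On $L$ the Liouville form is $(p'-p)\,dq+(q-q')\,dp'$, whose differential is $dp'\wedge dq'-dp\wedge dq=0$. Adding $(a,a^*)$ to $\Phi$ changes its cohomology class by that of $a^*dq-a\,dp$, because $p'-p$ is periodic. We can therefore make $L$ exact.

Let $K$ be the lift to $V$ of the sheaf given by Theorem~\ref{t:gui}. It is a kernel with $\ms(K)=\tilde L$. Put $QF=W_K(F)^\vee[N]$. By Lemma~\ref{l:fourier}, $QF$ is admissible and $\ms(QF)\subset\Phi(\ms(F))$. The same formula with $K_0$ in place of $K$ gives $F$. The operations do not increase $d$, so $d(QF,F)\le d(K,K_0)$, which is finite by \eqref{e:finite}.
\end{proof}

Now let $f$ be a symplectic endomorphism of $V/\Gamma$ with factor $c>1$. Assume that its linear part $A$ preserves $\{0\}\times X^*$ and does not have the eigenvalue $1$. Then $\tilde f=A\Phi+\mathrm{const}$, where $\Phi$ satisfies the conclusion of Lemma~\ref{l:move}. That conclusion is preserved when $\Phi$ is conjugated by a translation. Since $A-\mathrm{id}$ is invertible, we can move the origin so that
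\begin{equation}\label{e:normal}
\tilde f=A\Phi.
\end{equation}

\begin{lemma}\label{l:seq}
Let $U$ be a nonempty open set with $f(U)\subset U$. There is a $d$-Cauchy sequence $(F_m)_{m\ge m_0}$ of admissible sheaves such that $\ms(F_m)\subset A^{-m}\tilde U$ and the function
$$\sigma(q)=\lim_{m\to\infty}\ell\bigl((F_m)_q\bigr)$$
is continuous and not identically zero.
\end{lemma}

\begin{proof}
Take a closed ball $B\subset\tilde U$. For a bump function $u\ge0$ on $X$, the sheaf $\kk_{\{-u(q)\le t<0\}}$ is the kernel of $\kk_{\{t\ge-u\}}\to\kk_{\{t\ge0\}}$. It is admissible and has length $\max u$. Its set $\ms$ lies over $\supp u$, in the union of the zero section and the graph of $du$. Choosing $u$ with small support and small derivative, and translating, we obtain an admissible $F$ with $\ms(F)\subset B$ and $\kappa=\ell(F)>0$.

Let $C$ be the constant of Lemma~\ref{l:move}, and choose $m_0$ with $C\sum_{m\ge m_0}c^{-m}<\kappa/2$. The map $A^{-m_0}\tilde f^{m_0}$ is a symplectic diffeomorphism of $V$ and sends $B$ into $A^{-m_0}\tilde U$. By the extension after restriction principle, it agrees on $B$ with a compactly supported Hamiltonian diffeomorphism. Theorem~\ref{t:gks} gives an admissible $F_{m_0}$ of length $\kappa$ with $\ms(F_{m_0})\subset A^{-m_0}\tilde U$. Define
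$$F_{m+1}=(A_*)^{-m}\,Q\,(A_*)^mF_m.$$
By \eqref{e:normal}, $\Phi(\tilde U)\subset A^{-1}\tilde U$. So \eqref{e:affine} and induction give $\ms(F_m)\subset A^{-m}\tilde U$. Since $(A_*)^{-m}$ divides distances by $c^m$,
$$d(F_{m+1},F_m)\le Cc^{-m}.$$
Thus the sequence is Cauchy and $\ell(F_m)\ge\kappa/2$. The functions $q\mapsto\ell((F_m)_q)$ converge uniformly. By Lemma~\ref{l:local} they are continuous, and their suprema are at least $\kappa/(2N+2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
We can now prove the main result, which we restate.

\mainthm*

\begin{proof}
Weak mixing of $f^2$ implies that of $f$, so we may assume $c>1$. We must show that $f\times f$ is transitive. This map is a symplectic endomorphism for $\omega\oplus-\omega$. From now on we denote it by $f$, its torus by $V/\Gamma$ and its linear part by $A$. No eigenvalue of $A$ is a root of unity.

By Lemma~\ref{l:lag} there are linear symplectic coordinates $V=X\times X^*$ in which $P=\{0\}\times X^*$ is $A$-invariant and lies in the closure of the increasing union
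$$\Lambda=\bigcup_{m\ge0}A^{-m}\Gamma.$$
Put $N=\dim X$ and choose the origin so that \eqref{e:normal} holds.

Suppose that $f$ is not transitive, and let $U,U'$ be given by Lemma~\ref{l:two}. Lemma~\ref{l:seq} gives a sequence $(F_m)$ and a function $\sigma$ for $U$. The map $\iota f\iota$ of $V/\iota\Gamma$ also satisfies the assumptions of Subsection~\ref{s:inv}. It does so with the same origin, since conjugation by $\iota$ only changes the sign of the Liouville form on $L$. Applying Lemma~\ref{l:seq} to this map and to $\iota U'$, we get a sequence $(G_m)$ and a function $\sigma'$. Thus
\begin{equation}\label{e:where}
\ms(F_m)\subset A^{-m}\tilde U,\qquad\iota(\ms(G_m))\subset A^{-m}\tilde U'.
\end{equation}

We first arrange that $\sigma$ and $\sigma'$ are positive at a common point. As $A$ is transitive, there are $j\ge0$ and $\gamma\in\Gamma$ such that $g=A^j+\gamma$ maps a point of the open set $\{\sigma>0\}\times X^*$ into $\{\sigma'>0\}\times X^*$. Replace $F_m$ by $g_*F_{m+j}$. The new sequence is Cauchy, and it satisfies \eqref{e:where} because $A^{-m}\tilde U$ is $\Gamma$-invariant. By \eqref{e:affine} there is now a point $q_0$ with
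\begin{equation}\label{e:common}
\sigma(q_0)>0,\qquad\sigma'(q_0)>0.
\end{equation}

For $v\in V$ put
$$e_m(v)=\ell\Bigl(\int_X(v_*F_m)\star G_m\Bigr).$$
These functions are continuous by Lemma~\ref{l:local}(1), and
$$|e_m-e_{m'}|\le d(F_m,F_{m'})+d(G_m,G_{m'}).$$
So they converge uniformly to a continuous function $e$. If $v\in A^{-m}\Gamma$, then translation by $v$ preserves $A^{-m}\tilde U$, and $e_m(v)=0$ by \eqref{e:where} and \eqref{e:sep}. Hence $e$ vanishes on $\Lambda$, and therefore on $P$. It follows that $\sup_Pe_m\to0$.

The sheaf $E_m=F_m\star G_m$ is admissible, and $\ell((\hat E_m)_p)=e_m(0,-p)$. Using Lemma~\ref{l:local}(3), Fourier inversion and Lemma~\ref{l:local}(2) in turn, we obtain
\begin{align*}
\min\bigl\{\ell((F_m)_{q_0}),\ell((G_m)_{q_0})\bigr\}
&=\ell\bigl((E_m)_{q_0}\bigr)\le\ell(E_m)\\
&\le\ell(\hat E_m)\le(N+1)\sup_Pe_m.
\end{align*}
The right-hand side tends to zero, which contradicts \eqref{e:common}.
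\end{proof}

\section{Volume is not enough}

In this section $A$ is a linear endomorphism of $\T^3$ of degree $D\ge2$. We first build a smooth covering which preserves the two sides of a surface of infinite genus, and then correct its Jacobian.

\subsection{An invariant surface}
Take a Heegaard splitting $\T^3=H^+\cup H^-$ of genus $h$. The groups $\pi_1(H^\pm)$ surject onto $\pi_1(\T^3)$, so the sets $A^{-1}(H^\pm)$ are connected. They form a Heegaard splitting of genus $D(h-1)+1\ge h$. Stabilizing the first splitting once stabilizes the second $D$ times. By the Reidemeister--Singer theorem \cite{Si}, any two splittings with labelled sides become isotopic when stabilized to the same large genus. We may therefore assume that the second splitting is isotopic to a stabilization of the first.

We may also assume that $\partial H^+$ is a plane near a closed round ball $B$ centred on it. Choose disjoint closed balls $B_1,\dots,B_D\subset\Int B$, centred on this plane, whose radius is $\lambda^{-1}$ times that of $B$. Then $\theta=D\lambda^{-3}<1$. Perform the required stabilizations in a small ball in $\Int B\setminus\bigcup B_i$, and call the result $H_1^\pm$. There is a diffeomorphism $\psi$, isotopic to the identity, with $\psi(H_1^\pm)=A^{-1}(H^\pm)$.

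Choose similarities $B_i\to B$ which respect the sides of the plane and whose determinants have the sign of $\det A$. Compose them with the $D$ inverse branches of $A$ on $B$. This gives disjoint orientation-preserving embeddings of the $B_i$ which send their two halves into $A^{-1}(H^\pm)$. The splitting surface is connected. So, by the disc theorem and uniqueness of tubular neighbourhoods, an isotopy preserving this surface makes $\psi$ agree with these embeddings. The smooth covering $g=A\circ\psi$ then satisfies
$$g^{-1}(H^\pm)=H_1^\pm,\qquad g^{-1}(B)=\bigcup_iB_i,$$
and is a similarity of ratio $\lambda$ on each $B_i$.

The sets $B^j=g^{-j}(B)$ decrease to a Cantor set $Z$ of measure zero. The handlebodies $H_j^\pm=g^{-j}(H^\pm)$ and $H_{j+1}^\pm$ agree outside $B^j$. Put
$$U^\pm=\bigcup_j\bigl(\Int H_j^\pm\setminus B^j\bigr),\qquad\Sigma=\bigcup_j\bigl(\partial H_j^+\setminus B^j\bigr).$$
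Then $\Sigma$ is a smooth properly embedded surface in $\T^3\setminus Z$. Its sides are the disjoint open sets $U^\pm$, and $g^{-1}(U^\pm)=U^\pm$.

Each $U^\pm$ is connected, being an increasing union of open handlebodies from which half-balls along the boundary have been removed. The sets $U^\pm\cap\Int B$ are connected too. They consist of similar copies of the connected set $\Int(H_1^\pm\cap B)\setminus B^1$, each attached to a copy of the preceding generation along a hemisphere.

\begin{lemma}\label{l:div}
Let $O$ be $\T^3\setminus Z$ or $\Int B\setminus Z$. If $\beta\in C_c^\infty(O)$ has zero integral over both $U^+$ and $U^-$, then $\beta=\dv Y$ for a smooth vector field $Y$ which has compact support in $O$ and vanishes on $\Sigma$.
\end{lemma}

\begin{proof}
Use a partition of unity and volume-preserving charts in which $\Sigma=\{x_3=0\}$. Integrating from $\Sigma$ in the $x_3$ direction and cutting off, we find a compactly supported field $Y_1$ which vanishes on $\Sigma$ and has divergence $\beta$ near $\Sigma$. The function $\beta-\dv Y_1$ has compact support and zero integral in each of the connected open sets $U^\pm\cap O$. So it is the divergence of a field with compact support in their union.
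\end{proof}

\subsection{Proof of Theorem~\ref{t:vol}}
The statement to be proved is the following.

\volthm*

\begin{proof}
Let $\rho=|\det Dg|/D$ be the Jacobian of $\psi$. It equals $\theta^{-1}$ near $Z$. As $g\colon U^\pm\to U^\pm$ has degree $D$, the function $\rho-1$ has zero integral over $U^\pm$. We seek a Lipschitz vector field $Y$, smooth outside $Z$, with
\begin{equation}\label{e:div}
\dv Y=\rho-1\ \text{ on }\T^3\setminus Z,\qquad Y=0\ \text{ on }\Sigma\cup Z.
\end{equation}

For every integrable function $\beta$ supported in $B$,
\begin{equation}\label{e:scale}
\int_{U^\pm}\beta\circ g=\theta\int_{U^\pm}\beta.
\end{equation}
Take $\chi\in C_c^\infty(\Int B)$ equal to $1$ near $B^1$, and put $\eta=\chi-\chi\circ g$. Then $\eta\in C_c^\infty(\Int B\setminus Z)$, and $\sum_{j\ge0}\eta\circ g^j=\chi$ outside $Z$. By \eqref{e:scale} and Lemma~\ref{l:div},
$$\eta\circ g-\theta\eta=\dv Y_0,$$
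where $Y_0$ vanishes on $\Sigma$ and is supported in $\Int B\setminus B^r$ for some $r$.

The pull-back $Y_j$ of $Y_0$ under $g^j$ is supported in $B^j\setminus B^{j+r}$, where $g^j$ is locally a similarity of ratio $\lambda^j$. So $|Y_j|=O(\lambda^{-j})$, the derivatives of the $Y_j$ are uniformly bounded, and $\dv Y_j=(\dv Y_0)\circ g^j$. Each point lies in at most $r$ of the supports. Therefore $Y'=\sum_{j\ge0}Y_j$ is Lipschitz, is smooth outside $Z$, and vanishes on $\Sigma\cup Z$. Outside $Z$,
$$\dv Y'=(\chi-\eta)-\theta\chi=(1-\theta)\chi-\eta.$$
This function equals $1-\theta$ near $Z$, and by \eqref{e:scale} it has zero integral over $U^\pm$. Thus $\rho-1-\theta^{-1}\dv Y'$ vanishes near $Z$, and Lemma~\ref{l:div} writes it as $\dv Y''$. The field $Y=\theta^{-1}Y'+Y''$ solves \eqref{e:div}.

We finish with Moser's argument \cite{Mo}. Put $\rho_s=1+s(\rho-1)$, and let $\zeta_s$, $0\le s\le1$, be the flow of the Lipschitz field $-Y/\rho_s$. The maps $\zeta_s$ are bi-Lipschitz and fix $\Sigma\cup Z$ pointwise, so they preserve $U^\pm$. Outside $Z$ they are smooth, and \eqref{e:div} shows that $\zeta_s^*(\rho_s\,\mathrm{vol})$ does not depend on $s$. Hence $\varphi=\psi\circ\zeta_1$ has Jacobian $1$ outside the null set $Z$, and so preserves volume. The map $A\circ\varphi=g\circ\zeta_1$ preserves both $U^+$ and $U^-$, so it is not transitive.
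\end{proof}

\end{document}
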